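\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\renewcommand{\Re}{\operatorname{Re}}

\title{Critical Exponents for the Stochastic Sandpile on $\mathbb Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the stochastic sandpile on $\Z$, started from a Poisson configuration of density $\mu$, approaches its critical density $\mu_c$. The mean number of topplings per site diverges as $(\mu_c-\mu)^{-3+o(1)}$, and finite-size effects persist up to the length $(\mu_c-\mu)^{-2+o(1)}$. At $\mu_c$, stabilizing an interval of radius $n$ takes on average $n^{3/2+o(1)}$ topplings at its center, and the infinite system stays active.
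\end{abstract}

\section{Introduction}

Many slowly driven particle systems are believed to settle at the critical point of an underlying absorbing-state phase transition~\cite{DMVZ}. Physicists describe such a point by its critical exponents. For models with random topplings and symmetric jumps, rigorous work has mostly concerned the existence and the location of the transition.

This paper is about the Stochastic Sandpile Model (SSM) on $\Z$. A site holding at least two particles topples by sending two of them to independently chosen neighbors. Rolla and Sidoravicius~\cite{RS} proved that, for Poisson initial conditions of density $\mu$, there is $\mu_c\in[\frac14,1]$ such that the system fixates below $\mu_c$ and stays active above it. They asked what happens at $\mu_c$, and they named the critical exponents as a principal goal of the subject.

Since then, Podder and Rolla~\cite{PR} have shown that $\mu_c\ge\frac12$, and Hoffman, Hu, Richey and Rizzolo~\cite{HHRR} that $\mu_c<1$. The transition is non-trivial in every dimension~\cite{ST,CFT}, and the driven version of the model is studied in~\cite{CF,CKSU}. More is known for activated random walks on $\Z$. Hoffman, Johnson and Junge~\cite{HJJ} identified their critical density with the growth rate of a percolation process (see also~\cite{Forien}), and Johnson and Richey~\cite{JR} studied the number of topplings below that density. Critical scaling has been obtained for simpler relatives, such as the divisible sandpile~\cite{LMPU} and parking~\cite{BP}.

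Here we find the exponents that govern the SSM at $\mu_c$ and as $\mu\uparrow\mu_c$. The behavior at the critical point, left open in~\cite{RS}, follows as a consequence.

\paragraph{About the proof.}
We view toppling counts as paths crossing the stacks of instructions. This is an adaptation of the layer percolation of~\cite{HJJ}, and it relies on the half-topplings of~\cite{RS}. The paths are tractable once every site is given a random initial parity, a device used in~\cite{CF} to sample the stationary state.

Two further steps are needed. First, we show that the number of particles that $n$ sites can store fluctuates by at most $n^{1/2+o(1)}$. The tools are a martingale and a subadditivity estimate, in the spirit of Kesten~\cite{Kesten} and Alexander~\cite{Alexander}, iterated over scales. Second, we show that the Poisson sandpile, whose parities are not random, can be hidden inside the model with random parities. This uses the second-moment and size-biasing methods for directed polymers in weak disorder~\cite{Bolthausen,Birkner}.

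\medskip
Section~\ref{s:results} states the results, Section~\ref{s:paths} sets up the paths, and Section~\ref{s:strategy} outlines the argument. Section~\ref{s:conc} bounds the fluctuations and Section~\ref{s:upper} derives the upper bound on the number of topplings. Section~\ref{s:hide} deals with the parities and Section~\ref{s:lower} proves the lower bound. Section~\ref{s:final} lists what remains open.

\section{The model and results}\label{s:results}

The initial numbers of particles $\eta(x)$, $x\in\Z$, are i.i.d.\ Poisson variables of mean $\mu$. Each site with at least two particles topples at rate $1$. In a toppling, two particles leave the site, and each goes left or right with probability $\frac12$, independently. The system \emph{fixates} if every site topples finitely often, and \emph{stays active} otherwise.

We use the following facts about the Diaconis-Fulton representation~\cite[Section~3]{RS}. Attach to each site a stack of i.i.d.\ jump instructions. For finite $V\subset\Z$, topple unstable sites of $V$ until none is left. The number $m_V(x)$ of topplings at $x$ does not depend on the order, and it is non-decreasing in $V$ and in $\eta$. Write
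\[
m_n=m_{[-n,n]}(0),\qquad m_\infty=\lim_n m_n .
\]
Then $m_\infty$ is distributed as the total number of topplings at the origin in the infinite system. The probability of fixation equals $\Pb(m_\infty<\infty)$ and is $0$ or $1$.

\begin{theo}\label{t:main}
The system fixates a.s.\ if $\mu<\mu_c$ and stays active a.s.\ if $\mu\ge\mu_c$. For every $p>0$,
\[
\E\, m_\infty^p=(\mu_c-\mu)^{-3p+o(1)}\qquad\text{as }\mu\uparrow\mu_c .
\]
\end{theo}

This is a case of the following finite-size scaling.

\begin{theo}\label{t:fss}
Let $\mu\le\mu_c$ and $n\in\N\cup\{\infty\}$, and suppose that $\xi=\min\{n,(\mu_c-\mu)^{-2}\}$ is finite. There is an absolute constant $c_0>0$ such that, for all $\kappa,p>0$ and all $\xi$ larger than a constant depending on $\kappa$ and $p$,
\[
\Pb\big(m_n>\xi^{3/2-\kappa}\big)\ge c_0
\qquad\text{and}\qquad
\Pb(m_n>L)\le L^{-p}\quad\text{for all }L\ge\xi^{3/2+\kappa}.
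\]
In particular $\E\,m_n^p=\xi^{3p/2+o(1)}$ as $\xi\to\infty$.
\end{theo}

The proof also identifies $\mu_c$, with a rate of convergence, in terms of a variable $X_n$ that is defined in the next section and involves only $n$ sites.

\begin{theo}\label{t:rate}
We have $0\le \mu_c-\E X_n/n\le n^{-1/2+o(1)}$, and $\mu_c>\frac34$.
\end{theo}

A family of events indexed by $n$ holds \emph{with overwhelming probability} (w.o.p.) if the complements have probability $O(n^{-p})$ for every $p$. Polynomially many such events, with uniform bounds, hold simultaneously w.o.p. Intervals are intervals of integers.

\section{The Diaconis-Fulton representation as a path model}\label{s:paths}

\paragraph{Columns and paths.}
Let $G_x(\ell)$, $x,\ell\in\Z$, be i.i.d.\ with $\Pb(G=g)=2^{-g-1}$ for $g\ge0$. Put $R_x(0)=0$ and $R_x(\ell+1)=R_x(\ell)+G_x(\ell)$. The \emph{column} at $x$ is the up-right lattice path
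\[
\{(\ell,r)\in\Z^2: R_x(\ell)\le r\le R_x(\ell+1)\}.
\]
We call $\ell$ the \emph{level} and $(\ell,R_x(\ell))$ the \emph{first point} of that level. From the origin onwards, the column makes i.i.d.\ steps $(1,0)$ and $(0,1)$ with equal probabilities. We read these as the left and right jumps in the stack at $x$.

A \emph{path} on $[1,n]$ consists of a point $(\ell_x,r_x)$ of each column $x\in[1,n]$, together with two integers $r_0$ and $\ell_{n+1}$. It is \emph{non-negative} if all these numbers are. Its \emph{fluxes} are
\[
q_x=\ell_{x+1}-r_x,\qquad 0\le x\le n .
\]
If $\ell_x$ particles jump left and $r_x$ jump right from each site $x$, then $x$ gains $q_x-q_{x-1}$ particles.

Given signs $\phi_x=\pm1$, a point $(\ell,r)$ of column $x$ is \emph{even} if $\phi_x(-1)^{\ell+r}=1$, and \emph{odd} otherwise. A path is \emph{admissible} if
\begin{equation}\label{e:adm}
\eta(x)+q_x-q_{x-1}\le \mathbf 1\{(\ell_x,r_x)\text{ is even}\},\qquad x\in[1,n].
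\end{equation}
We use these notions in two settings.
\begin{itemize}
\item In the \emph{sandpile}, $\phi\equiv1$, $\eta$ is Poisson, and only non-negative paths are considered.
\item In the \emph{free model}, the $\phi_x$ are independent fair signs, $\eta\equiv0$, and all paths are allowed.
\end{itemize}
In both settings, the non-negative paths have a law that is symmetric under reflecting the line and exchanging $\ell$ with $r$.

\begin{lemma}[Least action]\label{l:lap}
In the sandpile, stabilizing an interval $V$ produces an admissible path on $V$ with $\ell_x+r_x=2m_V(x)$. Every admissible path on $V$ satisfies $\ell_x+r_x\ge 2m_V(x)$.
\end{lemma}
\begin{proof}
The first claim is clear. For the second, consider the first toppling in the stabilization that takes some site $x$ beyond $\ell_x+r_x$ instructions. Just before it, $x$ holds at least two particles and has used an even number $k\in\{\ell_x+r_x-1,\ell_x+r_x\}$ of instructions. It has received at most $r_{x-1}+\ell_{x+1}$ particles. So the left side of~\eqref{e:adm} is at least $2-(\ell_x+r_x-k)$. This is $2$ at an even point and $1$ at an odd point, a contradiction.
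\end{proof}

\paragraph{Guides and invariance.}
The \emph{guide} with start $r$ and fluxes $f_0,f_1,\dots$ is the path through the first points of the levels
\[
h_1=r+f_0,\qquad h_{x+1}=R_x(h_x)+f_x .
\]
A path with $r_0\ge r$ and $q_x\ge f_x$ for all $x$ lies above this guide, by induction on $x$.

The level $h_x$ depends only on earlier columns. Hence, if we re-center the free columns at the points of a guide and keep the parity of each point, we get i.i.d.\ free columns again. Re-centering subtracts $f_x$ from the fluxes of every path, so it preserves~\eqref{e:adm} when $f$ is constant. We obtain the following \emph{invariance} of the free model: the random set of vectors $(r_0;q_0,\dots,q_n)$ that come from admissible paths has the same law as its translate by $(r;q,\dots,q)$, for all $r,q\in\Z$.

\begin{lemma}[Envelopes]\label{l:env}
Fix $\delta>0$. Let $M\le H\le M^{10}$, and let $r,f_0,\dots,f_M$ be integers with $|r|+\sum|f_x|\le H$. W.o.p.\ in $M$, every path on $[1,M]$ with $r_0\le r$ and $q_x\le f_x$ for all $x$ satisfies
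\[
\ell_{x+1}\le r+f_0+\dots+f_x+M^\delta\sqrt{MH},\qquad 0\le x\le M .
\]
The same holds with the inequalities reversed and the error term subtracted.
\end{lemma}
\begin{proof}
Such a path lies below the sequence $h_1=r+f_0$, $h_{x+1}=R_x(h_x+1)+f_x$. Given the earlier columns, $h_{x+1}-h_x-f_x-1$ is a sum of $|h_x+1|$ independent centered geometric variables, up to a sign. Until the stated bound is violated in either direction, $|h_x|\le 2M^\delta H$. Bernstein's inequality for martingales bounds the probability of a violation by $Ce^{-cM^\delta}$. For the reversed statement, use the guide.
\end{proof}

\paragraph{Capacity.}
In the free model, let $X_n(r,q)$ be the maximum of $q_n-q$ over admissible paths on $[1,n]$ with $r_0=r$ and $q_0\le q$. We call $X_n=X_n(0,0)$ the \emph{capacity}. By invariance, all the $X_n(r,q)$ have the same law. A guide with constant flux is admissible, so $0\le X_n\le n$.

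Lowering the last flux of a path preserves admissibility. We may therefore continue a maximizing path by a maximizing path on the following columns. This gives
\begin{equation}\label{e:super}
X_{n+n'}\ge X_n+X'_{n'},
\end{equation}
where $X'_{n'}$ is a copy of $X_{n'}$ independent of $X_n$. Hence
\[
\rho:=\lim_n\E X_n/n=\sup_n\E X_n/n .
\]
We have $X_1=1$ unless level $0$ consists of a single odd point, so $\E X_1=\frac34$. Taking the lowest even point in the first column, when there is one, and then doing the best in the second column gives mean $\frac32$. With positive probability this fails in the second column while another even point of the first column succeeds. Thus $\E X_2>\frac32$ and
\begin{equation}\label{e:rho}
\rho>\tfrac34 .
\end{equation}

\section{Strategy of the proof}\label{s:strategy}

This section is only an overview. The flux of a path is, up to noise, the slope of its levels. By~\eqref{e:adm}, the best available slope after $n$ sites should be the capacity minus the number of particles. If the capacity is $\rho n$ up to $n^{1/2+o(1)}$, this slope is $(\rho-\mu)n$ up to $n^{1/2+o(1)}$. The drift takes over at distance $\xi=(\rho-\mu)^{-2}$. To remain non-negative until then, a path must start at a level of order $\xi\cdot\xi^{1/2}$, and by Lemma~\ref{l:lap} this level measures the number of topplings.

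The upper bound asks for one admissible path, and we may keep it at high levels. There the parities of the sandpile are nearly uniform, so the estimates for the free model apply.

The lower bound must exclude all low paths, and near level $0$ the sandpile is not close to the free model. For instance, one particle per site is a stable configuration, although its density exceeds $\mu_c$. We must use the law of $\eta$. We look inside the free columns for a random path of even points whose gains are i.i.d.\ Poisson. Seen from such a path, the free model is the sandpile. We show that one can be found after an arbitrarily small change of measure.

\section{Fluctuations of the capacity}\label{s:conc}

This section concerns the free model.

\begin{prop}\label{p:conc}
For every $\delta>0$, $|X_n-\rho n|\le n^{1/2+\delta}$ w.o.p.
\end{prop}

Call $\alpha\in[\frac12,1]$ \emph{good} if $|X_n-\rho n|\le n^{\alpha+\delta}$ w.o.p.\ for every $\delta>0$. Clearly $1$ is good. If $\alpha$ is good and $\delta>0$, then the following hold w.o.p.\ in $M$.
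\begin{itemize}
\item[(a)] On every subinterval of $[1,M]$, of length $j$ say, and for all $|r|,|q|\le M^7$, the capacity from the start $(r,q)$ is within $M^{\alpha+\delta}$ of $\rho j$.
\item[(b)] For all $|r|,|q|\le M^4$, every maximizing path for $X_M(r,q)$ satisfies $q_x\ge q+\rho x-2M^{\alpha+\delta}$ for $0\le x\le M$.
\end{itemize}
Item (a) is trivial for $j\le\sqrt M$ and is a union bound otherwise. In (b) we have $|q_x-q|\le M$, so $|r_x|\le M^7$ by Lemma~\ref{l:env}. Now apply (a) to $[1,M]$ and to $[x+1,M]$.

The next lemma says that a block of $M$ sites responds almost linearly to the numbers $a$ and $b$ of particles injected at its two ends.

\begin{lemma}[Blocks]\label{l:block}
Let $\alpha$ be good and let $\delta>0$ be small. Put $H=M^{1+2\alpha}$, $y=M^{\alpha+\delta}$ and
\[
\lambda(a,b)=a+\frac{b-a}{M+1}-\frac{\rho M}2 .
\]
W.o.p., the following hold for all integers $a,b\in[H,3H]$ and for the non-negative admissible paths on $[1,M]$ with $r_0=a$ and $\ell_{M+1}=b$.
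\begin{itemize}
\item[(i)] Each of them has $\ell_1\ge\lambda(a,b)-y$ and $r_M\ge\lambda(b,a)-y$.
\item[(ii)] One of them has $\ell_1\le\lambda(a,b)+y$ and $r_M\le\lambda(b,a)+y$.
\end{itemize}
\end{lemma}
\begin{proof}
Use (a), (b) and Lemma~\ref{l:env} with $\delta/2$ in place of $\delta$. The fluxes below are $O(H/M)$, so the error in Lemma~\ref{l:env} is $o(My)$. For $q^*=\lambda(a,b)-a$ we have
\begin{equation}\label{e:parabola}
a+\sum_{j=0}^x(q^*+\rho j)=a+\frac{x+1}{M+1}(b-a)-\frac\rho2(x+1)(M-x).
\end{equation}
This equals $b$ at $x=M$, and it is at least $H/2$ for $0\le x\le M$.

Suppose that $q_0<q^*-y$. By (a), $q_x\le q^*+\rho x-y/2$ for all $x$. Then $\ell_{M+1}<b$ by Lemma~\ref{l:env}. This proves the first inequality in (i), and the second follows by reflection.

Next take a maximizing path from the start $(a,\lfloor q^*+y\rfloor)$. By (b), its fluxes satisfy $q_x\ge q^*+\rho x+y/2$. By Lemma~\ref{l:env} and~\eqref{e:parabola}, it is non-negative and has $\ell_{M+1}\ge b$. Lowering $\ell_{M+1}$ to $b$, we get a path with the first property in (ii). By reflection there is also a path with the second property.

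Now take in each column the lower of the points of these two paths. At each site the new path agrees with one of the two and receives no more particles than that one does. So it is admissible, and it has both properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:conc}]
We show that if $\alpha\in(\frac12,1]$ is good, then so is
\[
\alpha'=\frac{6\alpha-1}{4\alpha+2}=\alpha-\frac{(2\alpha-1)^2}{4\alpha+2}.
\]
The iterates starting from $1$ decrease to $\frac12$, so this suffices.

Fix a small $\delta>0$. Cut $[1,N]$ into $K$ blocks of length $M$ or $M+1$, where $M\asymp N^{2/(2\alpha+1)}$ is chosen so that $H=M^{1+2\alpha}\ge100N^2$. Then $\sqrt K\,M^\alpha\asymp N^{\alpha'}$. Let $X=X_N(\lfloor 2H\rfloor,0)$ and $Y=\lceil3M^{\alpha+\delta}\rceil\le N$. Let $\mathcal F_i$ be generated by the first $i$ columns.

\emph{The effect of one block.} Fix a block $[i+1,j]$ and replace its columns by independent copies. In this new environment, define $X^\pm$ like $X$, but with $\pm Y$ added to the right side of~\eqref{e:adm} at the two sites $i$ and $j+1$. If $i=0$, the first change applies to the condition $q_0\le0$. If $j=N$, the second change is to add $\pm Y$ to the maximum.

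Each change translates by $\pm Y$ the fluxes with which the following columns can be entered. Applying invariance to the columns after $j+1$, and then to the columns after $i$, we get
\begin{equation}\label{e:shift}
\E[X^\pm\mid\mathcal F_j]=\E[X\mid\mathcal F_i]\pm2Y .
\end{equation}

Maximizing paths for $X$ and for $X^\pm$ have fluxes of absolute value at most $5N$. By Lemma~\ref{l:env}, w.o.p.\ all their coordinates lie in $[\frac32H,\frac52H]$. Also, w.o.p.\ Lemma~\ref{l:block} applies to both versions of the block.

Take a maximizing path for $X$ and keep $a=r_i$ and $b=\ell_{j+1}$. Replace its part inside the block by the path given by (ii) in the new environment. By (i), this increases $\ell_{i+1}$ and $r_j$ by at most $Y$. Outside the block, only the conditions at $i$ and $j+1$ are affected, each by at most $Y$. Hence $X\le X^+$. Exchanging the two environments gives $X^-\le X$.

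All these variables are $O(N)$. So~\eqref{e:shift} and Markov's inequality show that w.o.p.
\[
\big|\E[X\mid\mathcal F_j]-\E[X\mid\mathcal F_i]\big|\le2Y+1 .
\]
After truncating and re-centering these martingale increments, Azuma's inequality gives $|X-\E X|\le N^\delta\sqrt K\,Y$ w.o.p. Thus
\begin{equation}\label{e:mean}
|X_N-\E X_N|\le N^{\alpha'+3\delta}\qquad\text{w.o.p.}
\end{equation}

\emph{The mean.} Cut $[1,N^2]$ into $N$ blocks of length $N$. A maximizing path for $X_{N^2}$ has $|q_x|\le N^2$, and w.o.p.\ $|r_x|\le N^5$. Apply~\eqref{e:mean} to all blocks and all starts in this range. It follows that
\[
\frac{\E X_{N^2}}{N^2}\le\frac{\E X_N}N+2N^{\alpha'+3\delta-1}
\]
for large $N$. Summing along $N,N^2,N^4,\dots$ gives $0\le\rho N-\E X_N\le3N^{\alpha'+3\delta}$. Hence $\alpha'$ is good.
\end{proof}

From now on, (a), (b) and Lemma~\ref{l:block} are used with $\alpha=\frac12$.

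\section{Upper bound on the number of topplings}\label{s:upper}

\begin{prop}\label{p:upper}
For all $\kappa,p>0$ there is $C$ with the following property. If $\mu\le\rho$, $n\le\infty$ and $\xi=\min\{n,(\rho-\mu)^{-2}\}<\infty$, then $\Pb(m_n>L)\le CL^{-p}$ for all $L\ge\xi^{3/2+\kappa}$.
\end{prop}
\begin{proof}
We may assume that $L$ is a large integer. Choose $\delta<\frac16$ so small that $(1+3\delta)(\frac32+2\delta)\le\frac32+\kappa$. Define $T$ and $D$ by $L=T^{3/2+2\delta}$ and $D=T^{1/2+\delta}$, so that $T\ge\xi^{1+3\delta}$. Overwhelming probability now refers to $L$. Let
\[
g_x=\lfloor\rho x-x^{1/2+\delta}-D\rfloor .
\]

\emph{A path in the free model.} W.o.p.\ there is an admissible free path on $[1,\infty)$ with $r_0=0$, $q_0\le0$ and $q_x\ge g_x$ for all $x$. To build it, keep the flux at $0$ up to $x_0=\lfloor D/2\rfloor$. On each interval $(2^jx_0,2^{j+1}x_0]$, follow a maximizing path from the current start. By invariance and (b), this piece falls behind the slope $\rho$ by at most $2(2^jx_0)^{1/2+\delta/2}$, except with probability $O((2^jx_0)^{-p'})$ for any $p'$. Summing over $j$ proves the claim.

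This path lies above the guide with start $0$ and fluxes $g_x$. So it uses only the \emph{upper parts} of the columns, from the points of the guide onwards. After re-centering, these upper parts are independent stacks, each with an independent fair initial parity.

\emph{Transfer to the sandpile.} Let $(\ell_0,r_0)$ be the point of column $0$ with $\ell_0+r_0=2L$. W.o.p.\ both coordinates exceed $L/2$. Condition on this point and on $\eta$. Consider the guide in the sandpile columns with start $r_0$ and fluxes
\[
f_x=g_x-\eta(0)-\dots-\eta(x),
\]
and let $h_x$ be its levels. Given the earlier columns, and if $h_x\ge0$, the instructions above the guide in column $x$ are i.i.d. They are independent of the parity $(-1)^{h_x+R_x(h_x)}$, whose mean is $(-\frac13)^{h_x}$. We can therefore couple the upper parts with those of the free model, column by column, failing at $x$ with conditional probability at most $\min\{1,3^{-h_x}\}$.

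If the coupling succeeds on $[1,n]$, the free path becomes an admissible sandpile path with the given $r_0$ and with $q_0\le-\eta(0)$.

To bound the probability of failure, fix an integer $I>p+1$. W.o.p., $\eta(0)+\dots+\eta(x)\le\mu x+x^{1/2+\delta}+D$ for all $x$, and then
\[
f_x\ge(\rho-\mu)x-2x^{1/2+\delta}-2D-1 .
\]
For $x\le T$ this is at least $-5D$. By Lemma~\ref{l:env}, w.o.p.\ $h_x\ge L/4$ for all $x\le T+1$.

If $n>T$, then $\rho-\mu\ge T^{-1/(2+6\delta)}$, so $f_x\ge I$ for $x>T$. From then on, $h$ dominates a critical geometric branching process with $I$ immigrants per generation. The offspring generating function $1/(2-s)$ maps $\frac{k+1}{k+2}$ to $\frac{k+2}{k+3}$. So after $k$ further steps
\[
\E\,2^{-h}\le\Big(\frac{k+1}{k+2}\Big)^{L/4}(k+1)^{-I}.
\]
The sum over $k$ is $O(L^{1-I})$. Altogether the coupling fails with probability $O(L^{-p})$.

By reflection, the same construction works to the left of the origin and gives $q_{-1}\ge0$. Then~\eqref{e:adm} holds at the origin too, and Lemma~\ref{l:lap} yields $m_n\le L$.
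\end{proof}

\section{Hiding the sandpile in the free model}\label{s:hide}

\begin{prop}\label{p:hide}
For every $\theta>0$ there is $J$ such that the following holds for all $n$ and all $\mu\in[\frac34,2]$. The sandpile and the free model on $[1,n]$ can be coupled so that, with probability at least $1-\theta$, there is a path $\gamma$ in the free columns with these properties:
\begin{itemize}
\item its points are even, and its $r_0$ and $q_0$ lie in $[0,J]$;
\item its fluxes satisfy $q_x-q_{x-1}=\eta(x)$;
\item each sandpile stack is the part of the free column from $\gamma$ onwards.
\end{itemize}
On this event, adding $\gamma$ to an admissible sandpile path gives an admissible free path.
\end{prop}

\paragraph{The weights.}
Throughout this section $\varepsilon=3\cdot10^{-8}$.

\begin{lemma}\label{l:weights}
For every $\mu\ge\frac34$ there are probability distributions $\pi^+,\pi^-$ on $\N_0$ such that
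\begin{equation}\label{e:poisson}
\tfrac12\pi^+_k+\tfrac14\pi^-_k+\tfrac14\pi^-_{k-1}=e^{-\mu}\mu^k/k!\,,
\end{equation}
and such that the generating functions $A$ of $\frac12(\pi^++\pi^-)$ and $B$ of $\frac12(\pi^+-\pi^-)$ satisfy
\begin{equation}\label{e:AB}
|A(v)|^2+|B(v)|^2/\varepsilon\le1-\tfrac1{10}|1-v|^2\qquad\text{for }|v|=1 .
\end{equation}
\end{lemma}
\begin{proof}
Convolving $\pi^\pm$ with a Poisson law preserves~\eqref{e:AB}, so we may take $\mu=\frac34$. Let $\nu_k$ be the right side of~\eqref{e:poisson}. Put
\[
\pi^-_k=4o_k,\qquad\pi^+_k=2(\nu_k-o_k-o_{k-1}),\qquad o_{-1}=0,
\]
so that~\eqref{e:poisson} holds. The coefficients of $B$ are $\beta_k=\nu_k-3o_k-o_{k-1}$.

Choose $o_0,\dots,o_4$ so that $\beta_0=\dots=\beta_4=0$. This gives
\[
e^{3/4}(o_0,\dots,o_4)=\Big(\tfrac13,\tfrac5{36},\tfrac{41}{864},\tfrac{79}{10368},\tfrac{923}{497664}\Big).
\]
Let $o_6=\nu_7$ and $o_k=0$ for $k\ge7$, and choose $o_5$ so that $\sum o_k=\frac14$. To the digits shown,
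\[
10^6e^{3/4}\,(o_5,\ o_6,\ \tfrac12\pi^+_5,\ \tfrac12\pi^+_6,\ \beta_5,\ \beta_6)=(73.3,\ 26.5,\ 49.5,\ 147.4,\ -97.1,\ 94.4).
\]
Moreover $\pi_7^+=\beta_7=0$, and $\beta_k=\nu_k$ for $k\ge8$. So $\pi^\pm$ are probability distributions. Since $\sum\beta_k=0$,
\[
|B(v)|\le|1-v|\sum_{k\ge6}(k-5)\beta_k\le5\cdot10^{-5}\,|1-v| .
\]
The first coefficients of $A$ are $4o_0,4o_1,4o_2$. Hence
\[
|A(v)|^2\le1-16\,o_1(o_0+o_2)|1-v|^2\le1-0.188\,|1-v|^2 .
\]
Finally $(5\cdot10^{-5})^2/\varepsilon<0.084$.
\end{proof}

Consider one free column. Let $\sigma(\ell)=\pm1$ be the parity of the first point of level $\ell$, with $+1$ for even. Let $(\ell^*,r^*)$ be that point if it is even, and the next point of the column otherwise. In either case $(\ell^*,r^*)$ is even.

Starting from a state $(r,q)$, choose $j\in\N_0$, set $\ell=r+q+j$, and move to the state $(r^*,\ell^*-r)$. Give this step the weight $\pi_j^{\sigma(\ell)}$. Let $Z_n(r,q)$ be the total weight of all sequences of $n$ steps from $(r,q)$ through columns $1,\dots,n$, where the weight of a sequence is the product of the weights of its steps.

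Weight the law of the columns and of the choices in this way. At each step, $\sigma(\ell)$ is a fair sign independent of the instructions above the first point. By~\eqref{e:poisson}, the increments $j+\ell^*-\ell$ of $q$ are therefore i.i.d.\ Poisson under the weighted law. The columns from the points $(\ell^*,r^*)$ onwards are i.i.d.\ stacks, independent of these increments.

Now make $n+1$ steps from $(r_0,0)$, with $r_0$ uniform in $[0,J-1]$. This produces a path $\gamma$ as in Proposition~\ref{p:hide}, except that $q_0$ is a Poisson variable, which is at most $J$ with probability close to $1$. The weighted law of the columns has density
\[
\bar Z=\frac1J\sum_{r=0}^{J-1}Z_{n+1}(r,0)
\]
with respect to the free law. The proposition thus reduces to showing that
\begin{equation}\label{e:var}
\operatorname{Var}\bar Z\to0\quad\text{as }J\to\infty,\text{ uniformly in $n$ and $\mu$.}
\end{equation}

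\paragraph{The second moment.}
For $u,v$ on the unit circle, let $Y(\ell)=u^{r^*}v^{\ell^*-\ell}$. By re-centering, the covariances of the pair $(Y,\sigma Y)$ depend only on differences of levels. Let $\PP_{u,v}$ and $\PP^*_{u,v}$ be the spectral measures of $Y$ and $\sigma Y$. They are probability measures on the circle, and $\int w^d\,\PP_{u,v}(dw)=\E[Y(d)\overline{Y(0)}]$. Define a kernel $\mathcal T$ on the torus that sends $(u,v)$ to $(w,vw)$ according to the measure
\[
\big(1-\tfrac1{10}|1-vw|^2\big)\,(\PP_{u,v}+\varepsilon\PP^*_{u,v})(dw).
\]

We claim that
\begin{equation}\label{e:cov}
\E[Z_n(r,q)Z_n(r',q')]=\int u^{r-r'}v^{q-q'}\,\Lambda_n(du,dv),\qquad 0\le\Lambda_n\le\delta_{(1,1)}\mathcal T^n .
\end{equation}
This is clear for $n=0$. Separating the first column and using induction, the left side for $n+1$ equals
\[
\int v^{q-q'}\,\E\big[U(r+q)\overline{U(r'+q')}\big]\,d\Lambda_n,
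\qquad U(\ell)=\sum_jv^j\pi_j^{\sigma(\ell+j)}Y(\ell+j).
\]
The process $U$ is the sum of $Y$ filtered by $A(vw)$ and $\sigma Y$ filtered by $B(vw)$. By Cauchy-Schwarz, its spectral measure is at most
\[
\big(|A(vw)|^2+|B(vw)|^2/\varepsilon\big)(\PP_{u,v}+\varepsilon\PP^*_{u,v}).
\]
Together with~\eqref{e:AB}, this proves~\eqref{e:cov}.

We next compute the spectral measures. Write $g_\ell=v$ if $G(\ell)=0$ and $g_\ell=u$ otherwise. Then
\[
Y(\ell)=u^{R(\ell)}\Big(\frac{1+g_\ell}2+\sigma(\ell)\frac{1-g_\ell}2\Big),\qquad\sigma(\ell+1)=-(-1)^{G(\ell)}\sigma(\ell).
\]
Terms with a single factor $\sigma$ have mean zero. Put $\psi=\E u^G=\frac1{2-u}$ and $\chi=-\E(-u)^G=-\frac1{2+u}$. We have
\[
\E g=\tfrac12(u+v),\qquad\E[u^G\bar g]=\tfrac12(\bar v+\psi),\qquad\E[(-u)^G\bar g]=\tfrac12(\bar v+\chi).
\]
It follows that, for $d\ge1$, the $d$-th moments of $\PP_{u,v}$ and $\PP_{u,v}^*$ are $c_+\psi^d+c_-\chi^d$ and $c^*_+\psi^d+c^*_-\chi^d$, where
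\[
c_\pm=\frac{2\pm(u+v)}4\cdot\frac{3\pm\bar v(2\mp u)}4,\qquad
c^*_\pm=\frac{2\mp(u+v)}4\cdot\frac{1\mp\bar v(2\mp u)}4 .
\]
Let $z=1-v$, $s=|1-u|$ and $\varrho=|z|+s$. Expanding the product gives
\[
c_+=1-\tfrac1{16}\big(3|z|^2+2(1-u)\bar z+\bar v(1-u)^2\big),
\]
and therefore
\begin{equation}\label{e:c}
\big|c_+-1+\tfrac3{16}|z|^2\big|\le\tfrac18s\varrho,\qquad
|1-c_+|,\ |c_-|\le\tfrac3{16}\varrho^2,\qquad
|c^*_+|\le\tfrac1{16}\varrho^2\le1,\qquad|c^*_-|\le1 .
\end{equation}
For $u\ne\pm1$ both measures have bounded densities. So if $F$ is analytic in the disc, continuous up to the boundary except at $1$, and $O(|1-w|^{-2/3})$, then
\begin{equation}\label{e:analytic}
\int F\,d\PP_{u,v}=c_+F(\psi)+c_-F(\chi)+(1-c_+-c_-)F(0).
\end{equation}
The same holds for $\PP^*_{u,v}$ with $c^*_\pm$.

At $(u,v)=(1,1)$, the measure $\PP$ is the unit mass at $1$, and $\PP^*$ has moments $(-\frac13)^{|d|}$ and hence a bounded density. Therefore
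\[
\delta_{(1,1)}\mathcal T^n=\delta_{(1,1)}+\Gamma_1+\dots+\Gamma_n,\qquad\Gamma_{k+1}=\Gamma_k\mathcal T,
\]
where $\Gamma_1$ comes from $\varepsilon\PP^*_{1,1}$. By induction, the $u$-marginal of every $\Gamma_k$ is absolutely continuous. We will show that $\Gamma=\sum_k\Gamma_k$ is a finite measure. It does not depend on $\mu$, and by~\eqref{e:cov}
\[
\operatorname{Var}\bar Z\le\int\Big|\frac1J\sum_{r=0}^{J-1}u^r\Big|^2\,d\Gamma .
\]
So~\eqref{e:var} will follow by dominated convergence.

\paragraph{A Lyapunov function.}
The kernel $\mathcal T$ creates mass at rate $\varepsilon$ and loses mass when $v$ is away from $1$. The danger is that mass lingers near $u=v=1$. The next lemma controls this.

\begin{lemma}\label{l:lyap}
There is a function $V$ on the torus with $0\le V\le8s^{-2/3}$ such that $\mathcal TV\le V-\frac1{30}+5600\varrho^2$ whenever $u\ne\pm1$.
\end{lemma}
\begin{proof}
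For $|u|,|v|\le1$ with $u\neq1$, put $\omega=1/(1-u)$ and $z=1-v$. Then $\Re\omega\ge\frac12$ and $\Re z\ge0$. Define
\[
\tau=6(\omega+216^2)^{-1/3},\qquad W(u,v)=\omega^{2/3}\Big(6+\frac{\tau-z}{\tau+z}\Big),\qquad V=\Re W .
\]
We have $|\tau|\le\frac16$, and the angle between $\tau$ and $z$ is at most $\frac{2\pi}3$. Hence
\[
|\tau+z|^2\ge\max\big\{\tfrac34|\tau|^2,\ |\tau z|,\ \tfrac13|\tau-z|^2\big\}.
\]
In particular $V\ge\frac54|\omega|^{2/3}$ and $|W|\le(6+\sqrt3)|\omega|^{2/3}\le8|\omega|^{2/3}$.

Now let $(u,v)$ be on the torus, and put $W_1=W(\psi,v\psi)$. The point $(\psi,v\psi)$ is reached at time $1$ by the curve $\omega_t=\omega+t$, $v_t=v\omega/(\omega+t)$. Along it $|z_t|\le\varrho$ and $\dot z_t=v_t/\omega_t$. Omitting the index $t$,
\[
\dot W=\frac23\,\omega^{-1/3}\Big[6+\frac{\tau-z}{\tau+z}-\frac{\omega}{\omega+216^2}\,\frac{\tau z}{(\tau+z)^2}\Big]-\frac{2\omega^{-1/3}}{\tau}\cdot\frac{1-z}{(1+z/\tau)^2}.
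\]
Let $Q=|\omega^{-1/3}/\tau|\ge\frac16$ and $x=|z/\tau|$. The first term has modulus at most $6|\omega|^{-1/3}\le Q$. In the second term, the argument of $\omega^{-1/3}/\tau$ is at most $\frac\pi6$ in absolute value, and
\[
\Big|\frac{1-z}{(1+z/\tau)^2}-1\Big|\le\Big(\frac43+\frac2{\sqrt3}\Big)x+\frac43|z|\le2.75\,x .
\]
Hence $\Re\dot W\le Q(1-\sqrt3+5.5x)\le Q(-\frac13+20x^2)$. Also
\[
Qx^2\le|z|^2\big(|\omega|^{2/3}/216+216|\omega|^{-1/3}\big).
\]
Returning to the initial point, write $\Omega=|\omega+1|^{2/3}$. Integration over $t\in[0,1]$ gives
\begin{equation}\label{e:flow}
\Re W_1\le V-\tfrac1{18}+0.093\,\varrho^2\Omega+5450\,\varrho^2 .
\end{equation}

Apply~\eqref{e:analytic} to $F(w)=W(w,vw)$. We have $|F(0)|,|F(\chi)|\le8$ and $|W_1|\le8\Omega$. Moreover $\Re W_1\ge\frac54\Omega$ and $s\Omega=s^{1/3}|2-u|^{2/3}\le2.63$. By~\eqref{e:c},
\[
\Re\!\int F\,d\PP_{u,v}\le\Re W_1-\tfrac{15}{64}|z|^2\Omega+2.63\varrho+4.5\varrho^2,\qquad
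\Big|\int F\,d\PP^*_{u,v}\Big|\le32+\tfrac12\varrho^2\Omega .
\]
Since $V\ge0$, we may drop the factor $1-\frac1{10}|1-vw|^2$ from $\mathcal T$. After inserting~\eqref{e:flow}, the terms in $\varrho^2\Omega$ add up to at most
\[
0.1\varrho^2\Omega\le0.2|z|^2\Omega+0.53\varrho .
\]
The part $0.2|z|^2\Omega$ is absorbed by $\frac{15}{64}|z|^2\Omega$. Therefore
\[
\mathcal TV\le V-\tfrac1{18}+32\varepsilon+3.2\varrho+5455\varrho^2 .
\]
We conclude with $3.2\varrho\le0.02+128\varrho^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hide}]
It remains to show that $\Gamma$ is finite. Let $S=\Gamma_1+\dots+\Gamma_n$, and write $S(f)$ for the integral of $f$. The definition of $\mathcal T$ gives
\[
\Gamma_{k+1}(1)+\tfrac1{10}\Gamma_{k+1}(|z|^2)\le(1+\varepsilon)\Gamma_k(1),\qquad\Gamma_1(1)+\tfrac1{10}\Gamma_1(|z|^2)\le\varepsilon .
\]
Summing, $S(|z|^2)\le10\varepsilon(S(1)+1)$.

Since $|1-w|^2\le2|1-v|^2+2|1-vw|^2$, we have $S(s^2)\le(4+2\varepsilon)S(|z|^2)$. Hence $S(\varrho^2)\le10.1\,S(|z|^2)$. Summing Lemma~\ref{l:lyap} over $k$ now gives
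\[
S(1)\le30\,\Gamma_1(V)+30\cdot5600\,S(\varrho^2)\le30\,\Gamma_1(V)+0.51\,(S(1)+1).
\]
Here $\Gamma_1(V)<\infty$, because $s^{-2/3}$ is integrable on the circle. So $S(1)$ is bounded in $n$.
\end{proof}

\section{Lower bound on the number of topplings}\label{s:lower}

\begin{prop}\label{p:lower}
There is $c_0>0$ such that for every $\kappa\in(0,1)$, all large $n$ and all $\mu\in[\rho-n^{-1/2},\rho]$, we have $\Pb(m_n>n^{3/2-\kappa})\ge c_0$.
\end{prop}
\begin{proof}
By~\eqref{e:rho}, $\mu\ge\frac34$ for large $n$. Put
\[
k=n^{3/2-\kappa},\qquad t=\lceil k^{2/3}\rceil,\qquad\delta=\kappa/100,\qquad y=t^{1/2+\delta},
\]
so that $k=o(ty)$. Suppose that $\Pb(m_n>k)<c_0$, where $c_0$ is an absolute constant fixed below. We will deduce that the mean capacity exceeds $\rho$ per site at some scale, which is impossible.

\emph{Low paths have small fluxes.} We claim that, with probability tending to $1$, no admissible sandpile path on $[1,t]$ has $r_0\le2k$ and $q_0<-4y$. Indeed, by Proposition~\ref{p:hide} and (a), with probability arbitrarily close to $1$ every such path satisfies
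\[
q_x-q_0+\eta(1)+\dots+\eta(x)\le\rho x+y,\qquad x\le t .
\]
With probability tending to $1$, also $\eta(1)+\dots+\eta(x)\ge\rho x-y$ for all $x\le t$. Then all the fluxes are at most $-2y$, and Lemma~\ref{l:env} gives $\ell_{t+1}\le2k-2ty+o(ty)<0$. This is impossible for a sandpile path.

Let $N\in[n^{1-\kappa/3},n/4]$ and $n'=N-t$. Note that $y=o(\sqrt N)$. Let $E$ be the event that some admissible sandpile path on $[1,n']$ has
\[
\ell_1\le2k,\qquad q_0\le4y,\qquad q_{n'}\ge-4y .
\]
Consider the path obtained by stabilizing $[-n/2,n/2]$. By monotonicity, each of the sites $1$ and $n'$ topples at most $k$ times, except with probability $c_0$. Apply the claim to the right of $n'$, and its reflection to the left of $1$. We get $\Pb(E^c)\le3c_0$ for large $n$.

\emph{Adding particles.} Let $\Pb'$ be the law of the sandpile on $[1,n']$ with density $\mu'=\mu+20/\sqrt{n'}$. Its density with respect to $\Pb$ has second moment $e^{400/\mu}\le e^{534}$. By Cauchy-Schwarz, we can fix $c_0$ so that $\Pb'(E^c)\le0.02$. Since $\mu'\ge\rho+19/\sqrt{n'}$, Chebyshev's inequality gives
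\[
\Pb'\big(\eta(1)+\dots+\eta(n')<\rho n'+2\sqrt{n'}\big)\le0.01 .
\]
Apply Proposition~\ref{p:hide} with $\mu'$ and $\theta=0.02$. Then use invariance to add $2t^2$ to the starting level. With probability at least $0.95$, the free model on $[1,n']$ has an admissible path with
\begin{equation}\label{e:rich}
2t^2\le\ell_1\le2t^2+2J+2k,\qquad q_0\le5y,\qquad q_{n'}\ge\rho n'+2\sqrt{n'}-4y .
\end{equation}

\emph{Reaching this path from a fixed start.} Place $t$ more free columns on the left. Apply Lemma~\ref{l:block}(ii) to them with $M=t$, $H=t^2$, and
\[
a=\big\lfloor2t^2+\tfrac12\rho\,t(t+1)-6y(t+1)\big\rfloor,\qquad b=\ell_1 .
\]
The lemma holds for all $b$ at once, so $b$ may be random. We get a path whose last flux is at least $b-\lambda(b,a)-y\ge5y$, and whose first flux is at most $\lambda(a,b)-a+y\le-\rho t+8y$.

It can be joined to the path in~\eqref{e:rich}, because raising $q_0$ preserves~\eqref{e:adm} at site $1$. The number $a$ and the bound on the first flux are deterministic. By invariance, for large $n$,
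\begin{equation}\label{e:excess}
\Pb\big(X_N\ge\rho N+\sqrt N\big)\ge0.9\qquad\text{for all }N\in[n^{1-\kappa/3},n/4].
\end{equation}

\emph{The contradiction.} Let $D_N=(\rho N-X_N)_+$. By~\eqref{e:super}, $D_{2N}$ is at most the sum of two independent copies of $D_N$. For $N$ as in~\eqref{e:excess} we have $\Pb(D_N>0)\le0.1$, so H\"older's inequality gives
\[
\E D_{2N}^3\le2\,\E D_N^3+6\,\E D_N^2\,\E D_N\le2.6\,\E D_N^3 .
\]
Let $N_0$ and $N_1$ be the smallest and the largest powers of $2$ in this range. Proposition~\ref{p:conc} gives $\|D_{N_0}\|_3\le2N_0^{1/2+\delta}$. Since $2.6^{1/3}<2^{0.46}$ and $N_1/N_0\ge n^{\kappa/3}/16$,
\[
\E D_{N_1}\le2N_0^{1/2+\delta}(N_1/N_0)^{0.46}=o\big(\sqrt{N_1}\big).
\]
With~\eqref{e:excess}, this yields $\E X_{N_1}>\rho N_1$, contrary to the definition of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main}, \ref{t:fss} and~\ref{t:rate}]
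By Proposition~\ref{p:upper}, $m_\infty<\infty$ a.s.\ when $\mu<\rho$. By Proposition~\ref{p:lower}, $\Pb(m_\infty=\infty)\ge c_0$ when $\mu=\rho$. By the $0$-$1$ law and monotonicity, the system stays active a.s.\ for all $\mu\ge\rho$. Thus $\mu_c=\rho$.

The upper tail in Theorem~\ref{t:fss} is Proposition~\ref{p:upper}. The lower bound follows from Proposition~\ref{p:lower} applied to $m_{\lfloor\xi\rfloor}\le m_n$. Taking $n=\infty$ gives the moments in Theorem~\ref{t:main}. Theorem~\ref{t:rate} follows from Proposition~\ref{p:conc} and~\eqref{e:rho}.
\end{proof}

\section{Concluding remarks}\label{s:final}

The exponents $3$, $2$ and $\frac32$ are set by the fluctuations of the initial configuration. They need not agree with exponents measured in a steady state, where these fluctuations have been forgotten.

The proof of Proposition~\ref{p:upper} uses the initial law only through a tail bound on its partial sums. It therefore applies to every i.i.d.\ law with all moments finite. The lower bound is more demanding. For laws that have a Bernoulli$(\frac14)$ convolution factor, such as geometric laws of mean at least $\frac12$, the analogue of~\eqref{e:poisson} can be solved with $\pi^+=\pi^-$, and then $Z_n\equiv1$. The Poisson law has no such factor, but it is close enough to having one for Section~\ref{s:hide} to work.

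We close with what we have not proved. It is conjectured in~\cite{RS} that the system stays active at the critical density for all non-degenerate i.i.d.\ initial laws, where one must of course exclude laws supported on $\{0,1\}$. Our argument does not reach laws that are nearly supported on $\{0,1\}$. We expect that this case, as well as the removal of the $o(1)$ terms from our exponents, would follow from a bound $|X_n-\rho n|\le n^{1/2-c}$ for some $c>0$. The iteration of Section~\ref{s:conc} stops at $\frac12$. Finally, the path description is one-dimensional, and it says nothing about the exponents for $d\ge2$.

\end{document}
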